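\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Algebraic functions at $S$-unit points]{Algebraic functions at $S$-unit points, non-proper covers of tori and linear recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a polynomial whose coefficients are linear recurrences has an integral root, up to a subexponential denominator, for infinitely many indices. No dominant root is assumed. The case of degree one is the theorem of Corvaja and Zannier on the ratio of two recurrences. We also show that integral points are not Zariski dense on a generically finite cover of a torus whose divisor of non-properness has finite stabilizer. This gives new cases of the Lang--Vojta conjecture in every dimension $r\geq 2$ and over every ring of $S$-integers. Both results come from a decomposition theorem of Weil--Sprind\v{z}uk type for algebraic functions of several variables at $S$-unit points.
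\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, $S$ a finite set of places of $k$ which includes the archimedean ones, and $\OS$ the ring of $S$-integers. In \cite{CZratio}, Corvaja and Zannier proved the following strong form of the Hadamard quotient theorem.

\begin{theorem}[{\cite[Proposition 2.1]{CZratio}}]\label{CZ}
Let $F$ and $G$ be coprime linear recurrences over $k$ whose roots generate a torsion-free group. If $G$ has at least two roots, then $F(n)/G(n)\in\OS$ for only finitely many $n\in\NN$.
\end{theorem}

No root of $G$ is required to dominate the others. The same is true of the later bounds for greatest common divisors, and for heights of rational functions, at $S$-unit points \cite{BCZ}, \cite{CZheight}, \cite{Levin}, \cite{GW}. All of these results concern an equation $Gy=F$ of degree one in $y$.

Much less is known about an equation
\begin{equation}\label{eq:general}
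F_d(n)y^d+\dots+F_1(n)y+F_0(n)=0
\end{equation}
of higher degree. The case in which it is solvable for \emph{every} $n$ is treated in \cite{FZ} and \cite{Zannier}. When it is solvable only for infinitely many $n$, the known method expands $y$ in a Puiseux series, and this requires a dominance hypothesis; see \cite{CZpower}, \cite{CZnew}, \cite{CZanalytic} and \cite{FH}. Our aim is to extend Theorem \ref{CZ}, and the height estimates that followed it, to every degree $d$ with no such hypothesis.

We need some notation. Let $r\geq 1$ and $k[x^{\pm1}]=k[x_1^{\pm1},\dots,x_r^{\pm1}]$. For a Laurent polynomial $a$ and $w\in\RR^r$, let $\deg_w a$ be the maximum of $\langle m,w\rangle$ over the monomials $x^m$ of $a$, with $\deg_w0=-\infty$. Given
\begin{equation}\label{eq:P}
P=a_d(x)Y^d+\dots+a_1(x)Y+a_0(x),\qquad d\geq 1,\quad a_0a_d\neq0,
\end{equation}
we put
$$
\varphi_P(w,\rho):=\max_{j}\,(\deg_w a_j+j\rho)-\deg_w a_d=\sum_{i=1}^d\max\{\rho,\mu_i(w)\}\qquad(\rho\in\RR).
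$$
The second equality defines real numbers $\mu_1(w),\dots,\mu_d(w)$, the \emph{$w$-slopes} of $P$. Their multiplicities are the horizontal lengths of the sides of the Newton polygon of $P$ for $\deg_w$. For $u\in(k^\times)^r$, we write
$$
w_v(u):=(\log|u_1|_v,\dots,\log|u_r|_v)\quad\text{and}\quad h(u):=h(u_1)+\dots+h(u_r).
$$
Absolute values and heights are normalized in Section \ref{prelim}.

Our first theorem says that if an irreducible $P$ factors after specialization at an $S$-unit point, then each factor receives its proportional share of the denominator and of every Newton polygon.

\begin{theorem}\label{main}
Let $P$, as in \eqref{eq:P}, be irreducible in $k[x^{\pm1}][Y]$ and let $\epsilon>0$. There is a finite union $Z$ of translates of proper subtori of $\Gm^r$ with the following property. Let $u\in(\OS^\times)^r\setminus Z$ and put $w_v=w_v(u)$. Then $a_0(u)a_d(u)\neq 0$, and every monic divisor $R=\sum_{j=0}^e b_jY^j$ of $P(u,Y)$ in $k[Y]$, of degree $e$, satisfies
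\begin{equation}\label{eq:main1}
\Bigl|\sum_{v\notin S}\log\max_j|b_j|_v-\frac ed\sum_{v\in S}\deg_{w_v}a_d\Bigr|\leq\epsilon h(u)
\end{equation}
and, for all $v\in S$ and $\rho\in\RR$,
\begin{equation}\label{eq:main2}
\Bigl|\max_j\,(\log|b_j|_v+j\rho)-\frac ed\,\varphi_P(w_v,\rho)\Bigr|\leq\epsilon h(u).
\end{equation}
Moreover, every root $y\in\overline{k}$ of $P(u,Y)$ satisfies
\begin{equation}\label{eq:main3}
\Bigl|h(y)-\frac1d\sum_{v\in S}\max_j\deg_{w_v}a_j\Bigr|\leq\epsilon h(u).
\end{equation}
\end{theorem}

For $r=1$, statements of this kind are forms of Weil's decomposition theorem, and are due to Sprind\v{z}uk \cite{Sprindzuk}, Bombieri \cite{Bombieri} and D\`ebes \cite{Debes}. They reflect the fact that all heights on a curve are asymptotically proportional, which is false in higher dimension. For $d=1$, the estimate \eqref{eq:main1} amounts to Levin's bound \cite{Levin} for the part of $\gcd(a_0(u),a_1(u))$ outside $S$.

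We apply Theorem \ref{main} first to integral points. Let $X$ be a normal variety of dimension $r$ over $k$ and $\pi\colon X\to\Gm^r$ a dominant morphism. A set of points of $X(k)$ is \emph{$S$-integral} if it comes from the $\OS$-points of a model of finite type. The Lang--Vojta conjecture, with Kawamata's structure theorem \cite{Kawamata}, predicts that such a set can be Zariski dense only if $\pi$ is birational up to an isogeny and is proper in codimension one. We address the second prediction.

\begin{defn}
The \emph{divisor of non-properness} $J(\pi)$ is the union of the prime divisors $D\subset\Gm^r$ such that $\pi$ is not proper over any neighbourhood of the generic point of $D$.
\end{defn}

\begin{theorem}\label{nonproper}
Let $\pi\colon X\to\Gm^r$ be as above and let $\Omega\subset X(k)$ be $S$-integral.
\begin{enumerate}
\item If the stabilizer of $J(\pi)$ in $\Gm^r$ is finite, then $\Omega$ is not Zariski dense in $X$.
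\item If $J(\pi)\neq\emptyset$ and $\gamma\in(k^\times)^r$ has multiplicatively independent coordinates, then $\pi(\Omega)$ contains only finitely many powers of $\gamma$.
\end{enumerate}
\end{theorem}

If $\pi(X)$ omits a divisor $D$, then non-density is contained in the theorems of Laurent \cite{Laurent} and Vojta \cite{Vojta}. In Theorem \ref{nonproper} it is enough to delete, from a finite cover, just one of the components above $D$. For related results on surfaces we refer to \cite{HLX}, and for entire curves, where finite covers are also understood, to \cite{NWY}.

\begin{example}
Let $a_0,\dots,a_d$ be general polynomials of the same positive degree, and let $X\subset\Gm^r\times\mathbb{A}^1$ be the hypersurface $P=0$. Then $J(\pi)=\{a_d=0\}$ has finite stabilizer. So the solutions of $P(u,y)=0$ with $u\in(\OS^\times)^r$ and $y\in\OS$ are not Zariski dense in $X$. Here all $w$-slopes are zero, for every $w$.
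\end{example}

For rational points we obtain a criterion of Runge type, with no restriction on the size of $S$.

\begin{corollary}\label{runge}
Let $P$ be as in Theorem \ref{main} and let $1\leq e<d$. Let $\Sigma_e$ be the set of nonzero $w\in\RR^r$ such that $d/\gcd(d,e)$ divides the multiplicity of every $w$-slope of $P$. Suppose that no nonempty finite sum of elements of $\Sigma_e$ is zero. Then the points $u\in(\OS^\times)^r$ for which $P(u,Y)$ has a factor of degree $e$ over $k$ are not Zariski dense in $\Gm^r$.
\end{corollary}

We return to \eqref{eq:general}. Let $\Gamma\subset\OS^\times$ be a torsion-free group with basis $\gamma_1,\dots,\gamma_r$. Let $R_\Gamma$ be the ring of linear recurrences $F(n)=\sum_i p_i(n)\beta_i^n$, with nonzero $p_i\in k[t]$ and distinct \emph{roots} $\beta_i\in\Gamma$. The substitutions $t\mapsto n$ and $x_i\mapsto\gamma_i^n$ identify $R_\Gamma$ with $k[t,x^{\pm1}]$. For a place $v$, put $\|F\|_v=\max_i|\beta_i|_v$ and $\|0\|_v=0$. The \emph{$v$-slopes} of a polynomial over $R_\Gamma$ are defined as above, with $\log\|\cdot\|_v$ in place of $\deg_w$.

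\begin{theorem}\label{recurrence}
Let $P=F_dY^d+\dots+F_0$ be irreducible in $R_\Gamma[Y]$, with $d\geq1$ and $F_0F_d\neq0$. Write $P_n=\sum_jF_j(n)Y^j$.
\begin{enumerate}
\item The recurrence $F_d$ has exactly one root if and only if, for infinitely many $n$, there are a root $y_n\in\overline k$ of $P_n$ and an element $m_n\in k^\times$ such that $m_ny_n$ is integral over $\OS$ and $h(m_n)=\mathrm{o}(n)$.

In particular, if $F_d$ has at least two roots, then \eqref{eq:general} has a solution $y\in\OS$ for only finitely many $n$.
\item Let $g$ be the greatest common divisor of the multiplicities of the $v$-slopes of $P$, taken over all places $v$. For all but finitely many $n$, the degree of every factor of $P_n$ in $k[Y]$ is divisible by $d/g$. If $g=1$, then $P_n$ is irreducible for all large $n$.
\item For any choice of roots $y_n$ of $P_n$,
$$
\lim_{n\to\infty}\frac{h(y_n)}n=\frac1d\sum_{v}\log\max_j\|F_j\|_v.
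$$
\end{enumerate}
\end{theorem}

Part (ii) is an analogue of Sprind\v{z}uk's irreducibility theorem. It also allows the dominant root, in the results of \cite{CZpower} and \cite{CZnew} on perfect powers, to be replaced by the power of an arbitrary recurrence.

\begin{corollary}\label{powers}
Let $F,G\in R_\Gamma$ and $d\geq2$, and suppose that $\|F-G^d\|_v<\|G\|_v^d$ at some place $v$. If $F(n)$ is a $d$th power in $k$ for infinitely many $n$, then $F$ is a $d$th power in $R_\Gamma$.
\end{corollary}

\begin{example}
The integer
$$
\bigl((2+i)^n+(2-i)^n\bigr)^2\bigl((3+2i)^n+(3-2i)^n\bigr)^2+60^n+1
$$
is a square for only finitely many $n$. Indeed, take $\Gamma$ with basis $2\pm i$, $3\pm 2i$, $60$, and let $v$ be archimedean. The recurrence has degree one in the variable $60^n$, so it is not a square in $R_\Gamma$. It has no dominant root at any place.
\end{example}

We do not prove the Lang--Vojta conjecture for all covers of tori. The equation $y^2=1+u_1+u_2$, for instance, satisfies all the constraints of Theorem \ref{main}, and we say nothing about it. Our results are also ineffective.

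The proofs use the Subspace Theorem with moving targets of Ru and Vojta \cite{RV}. We apply it to monomial bases of a quotient ring, chosen separately at each place, as do Evertse and Ferretti \cite{EF} and Levin \cite{Levin}, and, with moving coefficients, Grieve and Wang \cite{GW}. Here the unknown root is one of the variables, and the degree in the units is taken much larger than the degree in the root. This bounds the denominator of each factor from below. The bounds for two complementary factors add up to the trivial upper bound, so all of the inequalities are equalities.

Section \ref{prelim} collects the background. We prove Theorem \ref{main} in Section \ref{proofmain}, Theorem \ref{nonproper} and Corollary \ref{runge} in Section \ref{covers}, and the results on recurrences in Section \ref{recs}.

\section{Preliminaries}\label{prelim}

\subsection{Heights and the Subspace Theorem}
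We normalize the absolute values $|\cdot|_v$ of $k$ so that the product formula holds and $h(a)=\sum_v\log^+|a|_v$ is the absolute logarithmic height. For a nonzero vector $z\in k^N$ we put $|z|_v=\max_i|z_i|_v$ and $h_{\mathbb P}(z)=\sum_v\log|z|_v$. A polynomial is identified with its vector of coefficients.

We use the following facts from \cite[\S1.6]{BG}, in which the constants depend only on the degrees. If $R$ divides $Q\neq 0$ in $k[Y]$, then $h_{\mathbb P}(R)\leq h_{\mathbb P}(Q)+\mathrm{O}(1)$. If $R$ is irreducible of degree $e$ and $R(y)=0$, then
\begin{equation}\label{eq:rootheight}
h_{\mathbb P}(R)=e\,h(y)+\mathrm{O}(1).
\end{equation}

\begin{theorem}[Schmidt, Schlickewei; see {\cite[Theorem 7.2.2]{BG}}]\label{subspace}
For each $v\in S$, let $L_{v,1},\dots,L_{v,N}$ be linearly independent linear forms in $N$ variables over $k$. Let $\epsilon>0$. Then
$$
\sum_{v\in S}\sum_{i=1}^N\log|L_{v,i}(z)|_v+N\sum_{v\notin S}\log|z|_v\geq-\epsilon h_{\mathbb P}(z)-\mathrm{O}(1)
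$$
for all $z\in k^N$ outside finitely many proper linear subspaces.
\end{theorem}

\begin{theorem}[Laurent \cite{Laurent}]\label{laurent}
The Zariski closure in $\Gm^r$ of a subset of $(\OS^\times)^r$ is a finite union of translates of subtori.
\end{theorem}

A sequence of $k$-points of a variety is \emph{generic} if each proper closed subset contains only finitely many of its terms. Since $k$ is countable, every Zariski dense set of $k$-points contains a generic sequence.

\subsection{Fields of sequences and moving targets}\label{fields}
Fix a nonprincipal ultrafilter on $\NN$ and positive numbers $H(\alpha)$, for $\alpha\in\NN$, which tend to infinity. In this subsection and in Section \ref{proofmain}, limits and the words ``almost all'' refer to this ultrafilter. Sequences $a=(a(\alpha))$ in $k$, identified when they agree for almost all $\alpha$, form a field. Its subsets
$$
\cF:=\Bigl\{a:\lim\frac{h(a(\alpha))}{H(\alpha)}<\infty\Bigr\}\quad\text{and}\quad
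\cK:=\Bigl\{a:\lim\frac{h(a(\alpha))}{H(\alpha)}=0\Bigr\}
$$
are subfields, and $k\subset\cK\subset\cF$. For $a\in\cF$, $v\in S$ and a nonzero vector $z\in\cF^N$, put
$$
\ell_v(a):=\lim\frac{\log|a(\alpha)|_v}{H(\alpha)}\quad\text{and}\quad
\nu(z):=\lim\frac1{H(\alpha)}\sum_{v\notin S}\log|z(\alpha)|_v .
$$
These limits are finite, except that $\ell_v(0)=-\infty$. For every $v\in S$, archimedean or not, $\exp\ell_v$ is a non-archimedean absolute value on $\cF$ which is trivial on $\cK$. The product formula gives
\begin{equation}\label{eq:product}
\nu(a)=-\sum_{v\in S}\ell_v(a)\qquad(a\in\cF^\times),
\end{equation}
and Gauss's lemma gives $\nu(RR')=\nu(R)+\nu(R')$ for nonzero $R,R'\in\cF[Y]$.

If the entries of $z'$ lie in the $\cK$-span of those of $z$, then $\nu(z')\leq\nu(z)$. Hence, for a nonzero finite-dimensional $\cK$-subspace $V\subset\cF$, we may define $\nu(V)=\nu(z)$, where the entries of $z$ are any finite spanning set.

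An \emph{$S$-unit of $\cF$} is an element represented by a sequence of $S$-units. Such an element $u$ satisfies $\sum_{v\in S}\ell_v(u)=0$, and it lies in $\cK$ if and only if $\ell_v(u)=0$ for all $v\in S$.

The next statement is the theorem of Ru and Vojta \cite{RV} in this language. We include its derivation from Theorem \ref{subspace}, which follows their use of a device of Steinmetz.

\begin{theorem}\label{moving}
Let $V\subset\cF$ be a $\cK$-subspace of finite dimension $N\geq1$. For each $v\in S$, let $B_v$ be a basis of $V$. Then
$$
\sum_{v\in S}\sum_{b\in B_v}\ell_v(b)+N\nu(V)\geq0 .
$$
\end{theorem}

\begin{proof}
Fix a basis $z_1,\dots,z_N$ of $V$, and consider the finitely many coordinates, in this basis, of the elements of the $B_v$. Let $W_m\subset\cK$ be the $k$-span of the products of at most $m$ of these coordinates, and let $\delta_m=\dim_kW_m$. Since $\delta_m$ grows at most polynomially, $\liminf\delta_{m+1}/\delta_m=1$.

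Choose a $k$-basis $(e_i)$ of $W_{m+1}$ whose first $\delta_m$ members span $W_m$. The products $e_iz_j$ are linearly independent over $k$. Let $z'$ be the vector of these products and $U$ their $k$-span. For each $v$, the elements $e_ib$, with $i\leq\delta_m$ and $b\in B_v$, lie in $U$ and are linearly independent over $k$. Complete them to a basis of $U$ using $N(\delta_{m+1}-\delta_m)$ entries of $z'$. This basis consists of the values at $z'$ of independent linear forms with coefficients in $k$.

Any given proper subspace is avoided by $z'(\alpha)$ for almost all $\alpha$. So Theorem \ref{subspace} applies to $z'(\alpha)$ for almost all $\alpha$. Divide by $H(\alpha)$, take the limit and let $\epsilon\to0$. Since $\ell_v(e_i)=0$ and $\nu(z')=\nu(V)$, we get
$$
\delta_m\sum_{v\in S}\sum_{b\in B_v}\ell_v(b)+N(\delta_{m+1}-\delta_m)\sum_{v\in S}\max_j\ell_v(z_j)+N\delta_{m+1}\nu(V)\geq0 .
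$$
Now divide by $\delta_m$ and let $\delta_{m+1}/\delta_m\to1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{Reduction to two key theorems}\label{setting}
Let $u=(u_1,\dots,u_r)$, with $r\geq1$, be a tuple of $S$-units of $\cF$. We call it \emph{independent} if $u^m\notin\cK$ for all nonzero $m\in\ZZ^r$. Put
$$
\omega_v:=(\ell_v(u_1),\dots,\ell_v(u_r))\quad\text{and}\quad \mathcal N(a):=\sum_{v\in S}\deg_{\omega_v}a,
$$
where $a$ is a nonzero Laurent polynomial. Then $\sum_{v\in S}\omega_v=0$. The function $\mathcal N$ is additive on products and vanishes on monomials.

In the next two theorems, $u$ is independent and $K_0$ is a subfield of $\cK$. The polynomial $P$ has the form \eqref{eq:P} and is irreducible in $K_0[x^{\pm1}][Y]$. Finally, $R=\sum_jb_jY^j$ is a monic divisor of $P(u,Y)$ in $\cF[Y]$, of degree $e$.

\begin{theorem}\label{key1}
We have $\nu(R)=\dfrac ed\,\mathcal N(a_d)$.
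\end{theorem}

\begin{theorem}\label{key2}
For all $v\in S$ and $\rho\in\RR$, we have
$$
\max_j\,(\ell_v(b_j)+j\rho)=\frac ed\,\varphi_P(\omega_v,\rho).
$$
\end{theorem}

For $d=1$, these correspond to \cite[Theorems 3.1 and 3.2]{GW}. We first show that they imply Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
Consider the set of $u\in(\OS^\times)^r$ at which $a_0a_d$ vanishes, or at which \eqref{eq:main1} or \eqref{eq:main2} fails for some $R$. We claim that it is not Zariski dense.

Otherwise it contains a generic sequence $u(\alpha)$, on which we may assume that $a_0a_d$ does not vanish. Let $R_\alpha$ be a divisor of $P(u(\alpha),Y)$ for which one of the two inequalities fails. Put $H(\alpha)=h(u(\alpha))$, which tends to infinity by Northcott's theorem. The coefficients of $R_\alpha$ have height $\mathrm{O}(H(\alpha))$. So we obtain a tuple $u$ of $S$-units of $\cF$ and a monic divisor $R\in\cF[Y]$ of $P(u,Y)$.

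The subgroup $\{m\in\ZZ^r:u^m\in\cK\}$ is saturated, and it is proper by the choice of $H$. After a monomial change of coordinates we may therefore write $u=(s,u')$, where the entries of $s$ lie in $\cK$ and $u'$ is a nonempty independent tuple. The vectors $\lim w_v(u(\alpha))/H(\alpha)$ take the form $(0,\omega'_v)$.

Since the sequence is generic, the entries of $s$ are algebraically independent over $k$. Put $K_0=k(s)$. By Gauss's lemma, $P(s,x',Y)$ is irreducible in $K_0[x'^{\pm1}][Y]$. Also
$$
\deg_{\omega_v'}a_j(s,x')=\deg_{(0,\omega'_v)}a_j=\lim\frac{\deg_{w_v(u(\alpha))}a_j}{H(\alpha)} .
$$
We apply the key theorems to $u'$, $P(s,x',Y)$ and $R$. By Theorem \ref{key1}, the left side of \eqref{eq:main1}, divided by $H(\alpha)$, has limit zero.

For \eqref{eq:main2}, write $\rho=H(\alpha)\rho'$ and divide by $H(\alpha)$. Both functions being compared are then maxima of finitely many affine functions of $\rho'$, with fixed linear parts and convergent constant terms. Hence they converge uniformly in $\rho'$, and their limits agree by Theorem \ref{key2}. Both inequalities therefore hold for almost all $\alpha$. This contradiction proves the claim.

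By Theorem \ref{laurent}, the claim gives \eqref{eq:main1} and \eqref{eq:main2} outside a set $Z$ of the required form. To get \eqref{eq:main3}, let $R$ be the minimal polynomial of $y$ over $k$. Add \eqref{eq:main1} to the inequalities \eqref{eq:main2} for $\rho=0$ and $v\in S$. This gives
$$
\Bigl|h_{\mathbb P}(R)-\frac ed\sum_{v\in S}\max_j\deg_{w_v}a_j\Bigr|\leq(\#S+1)\,\epsilon h(u).
$$
We conclude by \eqref{eq:rootheight}, after decreasing $\epsilon$ and adding finitely many points to $Z$.
\end{proof}

\subsection{Two lemmas}
For the rest of this section, $u$ is an independent tuple. The first lemma is a version of \cite[Lemmas 3.3 and 3.4]{GW}.

\begin{lemma}\label{borel}
The elements $u_1,\dots,u_r$ are algebraically independent over $\cK$. Moreover, $\ell_v(a(u))=\deg_{\omega_v}a$ for all $a\in\cK[x^{\pm1}]$ and $v\in S$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_N$ be monomials in $u$ which are linearly independent over $\cK$, and let $f=\sum c_iz_i$ with all $c_i\in\cK^\times$. The span $V$ of the $z_i$ has $\nu(V)=0$. For $v\in S$, form a basis $B_v$ by replacing with $f$ one of the $z_i$ for which $\ell_v(z_i)$ is largest. Since $\sum_{v\in S}\ell_v(z_i)=0$ for each $i$, Theorem \ref{moving} gives
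$$
\sum_{v\in S}\bigl(\ell_v(f)-\max_i\ell_v(z_i)\bigr)\geq0 .
$$
No term of this sum is positive, so
\begin{equation}\label{eq:max}
\ell_v(f)=\max_i\ell_v(z_i)\qquad(v\in S).
\end{equation}

Suppose that the monomials $u^m$, for $m\in\ZZ^r$, are linearly dependent over $\cK$. A minimal relation expresses one of them, say $z_0$, as such an $f$. By \eqref{eq:max}, $\ell_v(z_0/z_1)\geq0$ for all $v\in S$. These numbers have sum zero, so they all vanish and $z_0/z_1\in\cK$. This contradicts the independence of $u$. The first assertion follows, and the second is then \eqref{eq:max}.
\end{proof}

We may now identify $A:=\cK[x^{\pm1}]$ with $\cK[u^{\pm1}]\subset\cF$. It is a unique factorization domain whose units are the nonzero multiples of monomials. Let $E\subset\cF$ be its field of fractions. The next lemma is the main estimate of the paper.

\begin{lemma}\label{box}
Let $c\in\cF^\times$ be a root of an irreducible polynomial $Q=\sum_{j=0}^fq_jY^j\in A[Y]$ of degree $f$. Then
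\begin{equation}\label{eq:box}
f\,\nu(1,c)\geq\sum_{v\in S}\max_j\bigl(\ell_v(q_j)-(f-j)\ell_v(c)\bigr)\geq\mathcal N(q_f).
\end{equation}
\end{lemma}

\begin{proof}
The second inequality follows on taking $j=f$. For the first, we may multiply $Q$ by a monomial, since this does not change the middle sum. We assume that $Q\in\cK[x_1,\dots,x_r,Y]$ and that no $x_l$ divides $Q$. Let $f_l$ be the degree of $Q$ in $x_l$. For positive integers $M$ and $m$, consider the boxes of lattice points
$$
\Pi_0=[0,M)^r\times[0,m)\quad\text{and}\quad\Pi=\prod_{l=1}^r[0,M+f_l)\times[0,m+f)
$$
in $\ZZ^{r+1}$. In what follows, implied constants may depend on $m$ but not on $M$.

Let $V\subset\cF$ be the $\cK$-span of the elements $u^ic^j$ with $(i,j)\in\Pi$. By Lemma \ref{borel} and Gauss's lemma, a polynomial over $\cK$ vanishes at $(u,c)$ if and only if $Q$ divides it. Comparing degrees in each variable, the multiples of $Q$ supported in $\Pi$ are exactly the products $Qg$ with $g$ supported in $\Pi_0$. Hence
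\begin{equation}\label{eq:dim}
\dim V=\#\Pi-\#\Pi_0=fM^r+\mathrm{O}(M^{r-1}).
\end{equation}
Since the $u_l$ are $S$-units, we also have
\begin{equation}\label{eq:nuV}
\nu(V)=(m+f-1)\,\nu(1,c).
\end{equation}

Fix $v\in S$ and put $\theta_v=(\omega_v,\ell_v(c))\in\RR^{r+1}$. Order $\ZZ^{r+1}$ by the value of $\langle\,\cdot\,,\theta_v\rangle$, and break ties lexicographically. This total order is invariant under translation. Let $p_v$ be the largest exponent occurring in $Q$. By Lemma \ref{borel},
\begin{equation}\label{eq:pv}
\langle p_v,\theta_v\rangle=\max_j\bigl(\ell_v(q_j)+j\ell_v(c)\bigr).
\end{equation}
We have $p_v+\Pi_0\subset\Pi$. If $g\neq0$ is supported in $\Pi_0$, then the largest exponent of $Qg$ lies in $p_v+\Pi_0$. It follows that the elements $u^ic^j$, for $(i,j)\in\Pi\setminus(p_v+\Pi_0)$, are linearly independent. By \eqref{eq:dim}, they form a basis $B_v$ of $V$. Furthermore,
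$$
\sum_{b\in B_v}\ell_v(b)=\langle\xi,\theta_v\rangle-mM^r\langle p_v,\theta_v\rangle,
\qquad\text{where}\quad\xi:=\sum_{p\in\Pi}p-\sum_{p\in\Pi_0}p .
$$

The vector $\xi$ does not depend on $v$, and
$$
\sum_{v\in S}\theta_v=(0,\dots,0,\lambda),\qquad\text{where}\quad\lambda:=\sum_{v\in S}\ell_v(c).
$$
So only the last coordinate of $\xi$ survives the summation over $v$. That coordinate is
$$
\binom{m+f}2\prod_{l=1}^r(M+f_l)-\binom m2M^r=\Bigl(mf+\binom f2\Bigr)M^r+\mathrm{O}(M^{r-1}).
$$
Apply Theorem \ref{moving}, using \eqref{eq:dim} and \eqref{eq:nuV}. After dividing by $M^r$ and letting $M\to\infty$, we obtain
$$
\Bigl(mf+\binom f2\Bigr)\lambda-m\sum_{v\in S}\langle p_v,\theta_v\rangle+f(m+f-1)\,\nu(1,c)\geq0 .
$$
Now divide by $m$ and let $m\to\infty$. This gives
$$
f\,\nu(1,c)\geq\sum_{v\in S}\langle p_v,\theta_v\rangle-f\lambda,
$$
which by \eqref{eq:pv} is the first inequality of \eqref{eq:box}.
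\end{proof}

\subsection{Proof of the key theorems}
We begin by reducing both theorems to the case $K_0=\cK$. Over an algebraic closure of $\cK$, the polynomial $P$ is a unit times a product of irreducible polynomials which are conjugate over $K_0$. Conjugate polynomials contain the same monomials. Now $\varphi_P$ and $\mathcal N(a_d)$ depend only on the monomials of $P$, are additive on products, and are unchanged on multiplying $P$ by a unit. So if $P_i$ is an irreducible factor of $P$ in $A[Y]$, of degree $d_i$ and with leading coefficient $a^{(i)}$, then $d_i\geq1$ and
$$
\varphi_{P_i}=\frac{d_i}d\,\varphi_P,\qquad\mathcal N(a^{(i)})=\frac{d_i}d\,\mathcal N(a_d).
$$
Write $R=\prod R_i$, where $R_i\in\cF[Y]$ is monic and divides $P_i$. The left sides in Theorems \ref{key1} and \ref{key2} are additive on products. It is therefore enough to treat each pair $(P_i,R_i)$.

From now on, $P$ is irreducible in $A[Y]$. We may assume that $e\geq1$. The coefficients of $R$ generate a finite extension $L$ of $E$ inside $\cF$. Let $\sigma$ run over the $E$-embeddings of $L$ in an algebraic closure $\overline E$. The product of the $\sigma R$ is a monic polynomial over $E$, all of whose roots are roots of $P$. Hence
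\begin{equation}\label{eq:norm}
\prod_\sigma\sigma R=(P/a_d)^{\kappa},\qquad\text{where}\quad\kappa=\frac ed\,[L:E].
\end{equation}

\begin{proof}[Proof of Theorem \ref{key1}]
For each prime $p$ of $A$, extend the $p$-adic absolute value $|\cdot|_p$ to $\overline E$, and then to $\overline E[Y]$ by taking the maximum over the coefficients. Since $P$ is primitive, \eqref{eq:norm} gives
\begin{equation}\label{eq:content}
\prod_\sigma|\sigma R|_p=|a_d|_p^{-\kappa}.
\end{equation}
Each factor on the left is at least $1$, because $R$ is monic. In particular, each factor equals $1$ when $p\nmid a_d$.

The residue fields have characteristic zero. So all but finitely many integers $\tau$ satisfy $R(\tau)\neq0$ and $|(\sigma R)(\tau)|_p=|\sigma R|_p$, for all $\sigma$ and all $p\mid a_d$. Fix such a $\tau$ and put $c=R(\tau)\in L^\times$. Then
\begin{equation}\label{eq:c}
\max\{1,|\sigma c|_p\}=|\sigma R|_p\qquad\text{for all $\sigma$ and all $p$.}
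\end{equation}

Let $Q\in A[Y]$ be irreducible with $Q(c)=0$, of degree $f$ and with leading coefficient $q_f$. Then
$$
\prod_\sigma(Y-\sigma c)=(Q/q_f)^{[L:E]/f}.
$$
By Gauss's lemma, \eqref{eq:content} and \eqref{eq:c}, the elements $q_f^{[L:E]/f}$ and $a_d^\kappa$ have the same absolute value at every $p$. They thus differ by a unit of $A$, and so $\mathcal N(q_f)/f=(e/d)\,\mathcal N(a_d)$. Since $1$ and $c$ lie in the span of the coefficients of $R$, Lemma \ref{box} gives
\begin{equation}\label{eq:lower}
\nu(R)\geq\nu(1,c)\geq\frac ed\,\mathcal N(a_d).
\end{equation}

The complementary factor $R'=P/(a_dR)$ is also a monic polynomial in $\cF[Y]$. By the same argument, or trivially if $R'=1$,
\begin{equation}\label{eq:lower2}
\nu(R')\geq\frac{d-e}d\,\mathcal N(a_d).
\end{equation}
On the other hand, $\nu(P)\leq0$, because the coefficients of $P$ are $\cK$-linear combinations of $S$-units. Also $\nu(a_d)=-\mathcal N(a_d)$, by \eqref{eq:product} and Lemma \ref{borel}. Therefore
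$$
\nu(R)+\nu(R')=\nu(P)-\nu(a_d)\leq\mathcal N(a_d).
$$
This forces equality in \eqref{eq:lower} and \eqref{eq:lower2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key2}]
Fix $v\in S$. Extend the absolute value $\exp\ell_v$ from $E$ to $\overline E$, and write $\overline\ell_v$ for the logarithm of the extension. We claim that
\begin{equation}\label{eq:conj}
\overline\ell_v(\sigma c)=\ell_v(c)\qquad\text{for all $c\in L^\times$ and all $\sigma$.}
\end{equation}

Let $Q=\sum_{j=0}^fq_jY^j\in A[Y]$ be irreducible with $Q(c)=0$. Theorem \ref{key1}, applied to the divisor $Y-c$ of $Q$, gives $f\,\nu(1,c)=\mathcal N(q_f)$. So the second inequality in \eqref{eq:box} is an equality, and at each place of $S$ the maximum is attained for $j=f$. That is,
$$
\ell_v(q_j)\leq\ell_v(q_f)+(f-j)\ell_v(c)\qquad(0\leq j\leq f).
$$
If we had $\overline\ell_v(\sigma c)>\ell_v(c)$, then the leading term of $Q(\sigma c)$ would be strictly larger than all the others. This is impossible, since $Q(\sigma c)=0$. Hence $\overline\ell_v(\sigma c)\leq\ell_v(c)$. The same inequality for $1/c$ proves \eqref{eq:conj}.

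The function $\sum c_jY^j\mapsto\max_j(\overline\ell_v(c_j)+j\rho)$ is additive on products in $\overline E[Y]$. Apply it to \eqref{eq:norm}. By \eqref{eq:conj} and Lemma \ref{borel}, we get
$$
[L:E]\,\max_j\,(\ell_v(b_j)+j\rho)=\kappa\,\varphi_P(\omega_v,\rho),
$$
as required.
\end{proof}

\section{Integral and rational points on covers of tori}\label{covers}

Let $u(\alpha)$ be a generic sequence in $(\OS^\times)^r$. Along it, the left sides of \eqref{eq:main1} and \eqref{eq:main2} are $\mathrm{o}(h(u(\alpha)))$. After passing to a subsequence, we may assume that the limits
\begin{equation}\label{eq:omega}
\omega_v=\lim_{\alpha\to\infty}\frac{w_v(u(\alpha))}{h(u(\alpha))}\qquad(v\in S)
\end{equation}
exist. Their sum is zero. They are not all zero, since their positive coordinates add up to $1$.

We shall use the following observation twice. Suppose that $\sum_{v\in S}\omega_v=0$ and $\sum_{v\in S}\deg_{\omega_v}a=0$. If $x^m$ occurs in $a$, then $\langle m,\omega_v\rangle\leq\deg_{\omega_v}a$ for each $v$, and both sides have sum zero. So equality holds for each $v$, and
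\begin{equation}\label{eq:orth}
\langle m-m',\omega_v\rangle=0\quad\text{for all $v\in S$ and all monomials $x^m$, $x^{m'}$ of $a$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{nonproper}]
In both cases $J(\pi)\neq\emptyset$. We first construct a function which has a pole above each component of $J(\pi)$.

Let $X'$ be the normalization of $\Gm^r$ in $k(X)$. It is a normal affine variety, finite over $\Gm^r$, and $\pi$ factors through a birational morphism $X\to X'$. There is a closed set $W\subset\Gm^r$, of codimension at least two, outside which the fibres of $\pi$ are finite. By Zariski's Main Theorem, $X^\circ:=X\setminus\pi^{-1}(W)$ is an open subvariety of $X'$.

Let $D$ be a component of $J(\pi)$. If $X^\circ$ contained every point of $X'$ above the generic point of $D$, then $\pi$ would be finite over a neighbourhood of that generic point. So some prime divisor $D'\subset X'$ above $D$ is disjoint from $X^\circ$. By the approximation theorem for Krull domains \cite[Theorem 12.6]{Matsumura}, there is $y\in k(X)^\times$ with a pole along each chosen $D'$ and with no other poles on $X'$. Then $y$ is regular on $X^\circ$.

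Let $P$, as in \eqref{eq:P}, be an irreducible polynomial for $y$ over $k[x^{\pm1}]$. For each component $D$ of $J(\pi)$, the function $y$ is not integral over the local ring of $D$. Hence $a_d$ vanishes on $J(\pi)$.

Choose nonzero coprime $f,g\in k[x^{\pm1}]$ which vanish on $W$. After replacing them by powers, we may assume that $fy$ and $gy$ are regular on $X$. Enlarge $S$ so that $\pi(\Omega)\subset(\OS^\times)^r$ and so that $f$, $g$, $fy$ and $gy$ take values in $\OS$ on $\Omega$.

Suppose that (i) or (ii) is false. Then there is a sequence in $\Omega$ whose images $u(\alpha)$ form a generic sequence in $\Gm^r$. In case (ii) we take the $u(\alpha)$ to be distinct powers of $\gamma$. These form a generic sequence by Theorem \ref{laurent}, since a translate of a proper subtorus contains at most one of them. We discard the finitely many terms at which $fg$ vanishes, and we write $f$, $g$, $y$, $w_v$ and $h$ for the values along the sequence.

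For $v\notin S$, both $\max\{|f|_v,|g|_v\}$ and $|y|_v\max\{|f|_v,|g|_v\}$ are at most $1$. By the product formula,
\begin{align*}
\sum_{v\notin S}\log^+|y|_v&\leq-\sum_{v\notin S}\log\max\{|f|_v,|g|_v\}
=\sum_{v\in S}\log|g|_v-\sum_{v\notin S}\log^+|f/g|_v\\
&\leq\sum_{v\in S}\deg_{w_v}g-\sum_{v\notin S}\log^+|f/g|_v+\mathrm{O}(1).
\end{align*}
The last expression is $\mathrm{o}(h)$, by \eqref{eq:main1} for the irreducible polynomial $gY-f$. Now apply \eqref{eq:main1} to $P$ and its divisor $Y-y$. We find that $\sum_{v\in S}\deg_{w_v}a_d=\mathrm{o}(h)$. So the vectors \eqref{eq:omega} satisfy $\sum_{v\in S}\deg_{\omega_v}a_d=0$, and \eqref{eq:orth} holds for $a=a_d$.

Some $\omega_v$ is nonzero, so the differences $m-m'$ generate a group of rank less than $r$. Hence a subtorus of positive dimension preserves the hypersurface $a_d=0$. Being connected, it preserves every component of this hypersurface, and so it preserves $J(\pi)$. This is a contradiction in case (i).

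In case (ii) we have $\omega_v=\pm w_v(\gamma)/h(\gamma)$. By \eqref{eq:orth}, the $S$-unit $\gamma^{m-m'}$ has height zero. It is therefore a root of unity, and $m=m'$. Thus $a_d$ is a monomial, which contradicts $J(\pi)\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{runge}]
Suppose that there is a generic sequence of such points, and define $\omega_v$ by \eqref{eq:omega}. By \eqref{eq:main2}, the function $(e/d)\,\varphi_P(\omega_v,\cdot)$ is a limit of functions of the form $\rho\mapsto\max_{0\leq j\leq e}(c_j+j\rho)$. The $c_j$ are bounded above, so along a subsequence they converge in $[-\infty,\infty)$. The limit function thus has the same form, and its derivative takes integer values.

At an $\omega_v$-slope of multiplicity $\lambda$, this derivative jumps by $e\lambda/d$. Hence $d/\gcd(d,e)$ divides $\lambda$. So the nonzero vectors among the $\omega_v$ lie in $\Sigma_e$. They have sum zero, contrary to the hypothesis.
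\end{proof}

\section{Equations whose coefficients are linear recurrences}\label{recs}

\begin{proof}[Proof of Theorem \ref{recurrence}]
Let $n(\alpha)$ be a strictly increasing sequence of positive integers, and take $H(\alpha)=n(\alpha)$ in Section \ref{fields}. The sequence $n=(n(\alpha))$ lies in $\cK$ and is transcendental over $k$. The tuple $u=(\gamma_1^n,\dots,\gamma_r^n)$ is independent, because no nontrivial element of $\Gamma$ has height zero. By Gauss's lemma, $P$ is irreducible in $K_0[x^{\pm1}][Y]$, where $K_0=k(n)$. We are thus in the setting of Section \ref{setting}, with
$$
\omega_v=(\log|\gamma_1|_v,\dots,\log|\gamma_r|_v)\quad\text{and}\quad\deg_{\omega_v}F_j=\log\|F_j\|_v\qquad(v\in S).
$$
As the sequence $n(\alpha)$ is arbitrary, Lemma \ref{borel} shows that $F_0(n)F_d(n)\neq0$ for all large $n$. Monic divisors $R_\alpha\in k[Y]$ of the $P_{n(\alpha)}$ have height $\mathrm{O}(n(\alpha))$. They therefore define a monic divisor $R\in\cF[Y]$ of $P(u,Y)$, of some degree $e$. We also note that for $v\notin S$ we have $\|F_j\|_v=1$ whenever $F_j\neq0$, so that there is a single $v$-slope, of multiplicity $d$.

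(i) Suppose that $y_n$ and $m_n$ exist for $n=n(\alpha)$, and let $R_\alpha$ be the minimal polynomial of $y_n$ over $k$. Since $m_ny_n$ is integral over $\OS$,
$$
0\leq\sum_{v\notin S}\log|R_\alpha|_v\leq d\,h(m_n)=\mathrm{o}(n).
$$
So $\nu(R)=0$, and Theorem \ref{key1} gives $\mathcal N(F_d)=0$. By \eqref{eq:orth}, the quotient of any two roots of $F_d$ has height zero. As $\Gamma$ is torsion-free, $F_d$ has only one root.

Conversely, multiply $P$ by a constant so that $F_j(n)\in\OS$ for all $j$ and $n$, and suppose that $F_d(n)=p(n)\beta^n$. For every root $y_n$, the number $F_d(n)y_n$ is integral over $\OS$. Since $\beta$ is an $S$-unit, we may take $m_n=p(n)$ for all large $n$.

(ii) Suppose that infinitely many $P_n$ have a factor of degree $e$ over $k$, and form $R$ from these factors. By Theorem \ref{key2}, the derivative of $(e/d)\,\varphi_P(\omega_v,\cdot)$ takes integer values for each $v\in S$. So $e\lambda/d\in\ZZ$ whenever $\lambda$ is the multiplicity of a $v$-slope, and this is trivially true for $v\notin S$. Hence $eg/d\in\ZZ$.

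(iii) Let $R_\alpha$ be the minimal polynomial of $y_{n(\alpha)}$ over $k$. Use \eqref{eq:rootheight}, Theorem \ref{key1}, and Theorem \ref{key2} with $\rho=0$. Along the ultrafilter, we get
$$
\lim\frac{h(y_{n(\alpha)})}{n(\alpha)}=\frac1e\Bigl(\nu(R)+\sum_{v\in S}\max_j\ell_v(b_j)\Bigr)=\frac1d\sum_{v\in S}\log\max_j\|F_j\|_v .
$$
This holds for every increasing sequence $n(\alpha)$, so the ordinary limit exists and has the stated value.
\end{proof}

\begin{proof}[Proof of Corollary \ref{powers}]
We may assume that $F\neq G^d$. Let $k'$ be obtained from $k$ by adjoining the $d$th roots of unity, and extend $v$ to $k'$. Consider
$$
Q=(Y+G)^d-F=Y^d+\dots+dG^{d-1}Y+(G^d-F).
$$
By hypothesis, $Q$ has the $v$-slope $\log\|G\|_v$ with multiplicity $d-1$, and a smaller $v$-slope $\mu$ with multiplicity one. So exactly one monic irreducible factor $P$ of $Q$ over $R_\Gamma\otimes k'$ has the slope $\mu$, and it has this slope with multiplicity one. The conjugates of $P$ over $k$ divide $Q$ and contain the same monomials as $P$. By uniqueness they all equal $P$, and so $P\in R_\Gamma[Y]$.

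By Theorem \ref{recurrence} (ii), applied over $k'$, the polynomial $P_n$ is irreducible over $k'$ for all large $n$. But $Q_n$ splits into linear factors over $k'$ whenever $F(n)$ is a $d$th power in $k$. Hence $P=Y-G'$ for some $G'\in R_\Gamma$, and $F=(G+G')^d$.
\end{proof}

\end{document}
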